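\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,longtable}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\g{\mathfrak g}
\newcommand\m{\mathfrak m}
\newcommand\Orb{\mathbb O}
\newcommand\Str{\mathcal O}
\newcommand\E{\mathcal E}
\newcommand\A{\mathcal A}
\newcommand\HC{\mathcal H}
\newcommand\T{\mathcal T}
\newcommand\End{\operatorname{End}}
\newcommand\sEnd{\mathcal{E}nd}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\gr{\operatorname{gr}}
\newcommand\rad{\operatorname{rad}}
\newcommand\soc{\operatorname{soc}}
\newcommand\Gr{\operatorname{Gr}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ques}[Thm]{Question}
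\numberwithin{equation}{section}
\title[Noncommutative resolutions and the Joseph ideal]
{Noncommutative crepant resolutions of symplectic singularities and the Joseph ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
A conical symplectic singularity has a noncommutative crepant resolution if it has a
projective symplectic resolution or is a finite quotient singularity. We show that in general
such a resolution need not exist. We prove that noncommutative crepant resolutions
survive Poisson deformation and quantization, and we find an obstruction in the category of
Harish-Chandra bimodules over the Joseph quotient. As a result, the closure of the minimal
nilpotent orbit has a noncommutative crepant resolution exactly when the Lie algebra is not of
type $D_n$, $n\geqslant4$, or $E$. A transversal slice in a simply laced affine Grassmannian
has one exactly when it has a projective symplectic resolution.
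\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
All algebras and varieties are over $\C$.

\subsection{Noncommutative crepant resolutions}
Let $R$ be a normal Gorenstein domain which is either finitely generated or local.

\begin{defi}[\cite{VdB}]
A nonzero finitely generated reflexive $R$-module $M$ is called {\it modifying} if
$\End_R(M)$ is a maximal Cohen--Macaulay $R$-module. If, moreover, $\End_R(M)$ has finite
global dimension, then it is called a {\it noncommutative crepant resolution} (NCCR) of $R$.
\end{defi}

Both notions are preserved by localization and completion. We say that an affine variety $X$
has an NCCR if $\C[X]$ does, and that a germ $(X,x)$ has an NCCR if the completed local ring
$\widehat{\Str}_{X,x}$ does.

A {\it conical symplectic singularity} is an affine variety $X$ with symplectic singularities in
the sense of \cite{Beauville} and with a $\C^\times$-action that contracts $X$ to a point $0$
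and gives the symplectic form a positive weight. Such an $X$ has rational Gorenstein
singularities and finitely many symplectic leaves \cite{Beauville,Kaledin1}. It always has a
$\mathbb Q$-factorial terminalization $Y\to X$, but $Y$ is often singular. So one may ask
whether a noncommutative substitute for a symplectic resolution is always available.

\begin{Ques}\label{Ques}
Does every conical symplectic singularity have an NCCR?
\end{Ques}

The answer is positive in many cases. For a finite quotient of a symplectic vector space one
takes the skew group algebra. If $X$ has a projective symplectic resolution, then Kaledin
\cite{Kaledin2} constructed a tilting bundle on it, whose endomorphism algebra is an NCCR.
Explicit versions are due to Hara \cite{Hara} for the minimal orbit in type $A$ and to Webster
\cite{Webster} for resolved Coulomb branches. Noncommutative or categorical resolutions,
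possibly twisted by a Brauer class, are also known for many reductive quotients and moduli
spaces that have no crepant resolution. See \v{S}penko and Van den Bergh \cite{SVdB} and
P\u{a}durariu and Toda \cite{PT}.

The standard obstructions do not help with Question \ref{Ques}. A variety with an NCCR has
rational singularities \cite{StVdB}, but this is automatic here. The results of Dao \cite{Dao}
and \v{C}esnavi\v{c}ius \cite{Ces} exclude NCCRs for singular complete intersections that are
regular in codimension $3$, but no symplectic singularity is of that kind \cite{Beauville}.
As far as we know, no conical symplectic singularity without an NCCR has been exhibited.

\subsection{Main results}
Let $\g$ be a simple Lie algebra and $\Orb\subset\g$ its minimal nonzero nilpotent orbit. Our
first theorem answers Question \ref{Ques} in the negative.

\begin{Thm}\label{Thm:min}
The following conditions are equivalent.
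\begin{itemize}
\item[(i)] The variety $\overline{\Orb}$ has an NCCR.
\item[(ii)] The germ $(\overline{\Orb},0)$ has an NCCR.
\item[(iii)] The type of $\g$ is none of $D_n$ $(n\geqslant4)$, $E_6$, $E_7$, $E_8$.
\end{itemize}
\end{Thm}

The closest earlier work concerns the adjoint variety $Z=\Orb/\C^\times$. Kuznetsov
\cite{Kuz_Lef} showed that rectangular Lefschetz decompositions of the derived category of a
Fano variety give crepant categorical resolutions of a cone over it. In types $B$, $F$, $G$
such decompositions of $D^b(Z)$ were constructed by Kuznetsov \cite{Kuz_iso,Kuz_hyp} and
Smirnov \cite{Smirnov}; see \cite{KS} for the general picture. The existence part of Theorem
\ref{Thm:min} is deduced from these results by a cohomology computation. In types $D$ and $E$
the index of $Z$ does not divide the rank of $K_0(Z)$, so this construction is unavailable.
However, it is not clear that every NCCR of a cone arises from this construction: a priori it
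may have elements of negative degree for every choice of a grading. Our proof of nonexistence
goes through quantization instead.

The second theorem carries the obstruction over to other varieties.

\begin{Thm}\label{Thm:term}
Let $X$ be a conical symplectic singularity and $Y\to X$ a $\mathbb Q$-factorial
terminalization. If $(X,0)$ has an NCCR, then so does $(Y,y)$ for every $y\in Y$.
\end{Thm}

Finally, let $G$ be a semisimple group of adjoint type and $\Gr$ its affine Grassmannian. For
dominant coweights $\mu\leqslant\lambda$, let $\mathcal W^\lambda_\mu$ be the transversal slice to the
orbit $\Gr^\mu$ in the Schubert variety $\overline{\Gr}{}^\lambda$, see \cite{KWWY}. It is a
conical symplectic singularity. For simply laced $G$ these slices are Coulomb branches of quiver
gauge theories \cite{BFN}.

\begin{Thm}\label{Thm:slices}
Let $G$ be simply laced. Then $\mathcal W^\lambda_\mu$ has an NCCR if and only if it has a
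projective symplectic resolution. If $\mu$ is zero or minuscule, this happens exactly when
$\lambda$ is a sum of minuscule coweights.
\end{Thm}

The pairs $(\lambda,\mu)$ for which a symplectic resolution exists are described in
\cite[Theorem 2.9]{KWWY}. The assumption on $G$ cannot be dropped. Indeed, the minimal orbit
closures of types $B_n$ ($n\geqslant 3$), $F_4$, $G_2$ are slices of this kind, and they have
an NCCR but no symplectic resolution. We do not classify the slices with an NCCR in the non
simply laced types.

\subsection{The content of the paper}
Section \ref{S_def} develops the deformation theory of modifying modules. In Subsection
\ref{SS_der} we lift derivations to such modules. This shows that they respect gradings and
product decompositions. In Subsection \ref{SS_def} we deform a modifying module along a graded
deformation of $X$, commutative or not, so that its endomorphism algebra deforms flatly.

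The theorems are proved in Section \ref{S_app}. In Subsection \ref{SS_HC} we describe the
Harish-Chandra bimodules over the Joseph quotient in types $D$ and $E$ and show that each
nonprojective one has a self-extension of small degree. In Subsection \ref{SS_DE} we deduce that
the quantization of an NCCR would be Morita equivalent to the Joseph quotient, whose global
dimension is infinite. The other types are treated in Subsection \ref{SS_BFG}. Subsections
\ref{SS_term} and \ref{SS_slices} contain the proofs of Theorems \ref{Thm:term} and
\ref{Thm:slices}.

\subsection{Notation and conventions}
Filtrations are increasing, exhaustive, indexed by $\Z$, and zero in sufficiently negative
degrees. The parameter $\hbar$ is central of degree $1$. We say that a derivation $\delta$ of
an algebra $R$ {\it lifts} to a module $M$ if there is an additive map $\nabla:M\to M$ with
$\nabla(mr)=\nabla(m)r+m\delta(r)$.

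\begin{longtable}{p{2.6cm} p{9.4cm}}
$\gr B$& the associated graded of a filtered algebra or module $B$.\\
$\rad P,\ \soc P$& the radical and the socle of a finite length object $P$.\\
$\widehat S$& the completion of a positively graded algebra $S$ at its homogeneous maximal ideal.\\
$V(\nu)$& the irreducible $\g$-module with highest weight $\nu$.\\
$\alpha_i,\ \omega_i,\ s_i$& the simple roots, fundamental weights and simple reflections, in Bourbaki's numbering.\\
$\rho$& the sum of the fundamental weights.
\end{longtable}

\section{Deformations of modifying modules}\label{S_def}
\subsection{Lifting derivations}\label{SS_der}
We use the following standard fact, see \cite{LvO}.

\begin{Lem}\label{Lem:filt}
Let $B$ be a filtered algebra with $\gr B$ Noetherian, and let $Q,Q'$ be $B$-modules with good
filtrations. Then
$$\dim\Ext^i_B(Q,Q')\leqslant\dim\Ext^i_{\gr B}(\gr Q,\gr Q').$$
In particular, if $\gr B$ has finite graded global dimension, then $B$ has finite global
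dimension.
\end{Lem}

In the rest of this subsection $R$ and $R_0$ denote completed local rings of varieties with
rational Gorenstein singularities. The depth count in the next proof is well known, compare
\cite{Dao}.

\begin{Lem}\label{Lem:der}
Every derivation $\delta$ of $R$ lifts to every modifying $R$-module $M$.
\end{Lem}
\begin{proof}
The formula $(m,m')r=(mr,m'r+m\delta(r))$ makes $M\oplus M$ a self-extension of $M$, which splits
if and only if $\delta$ lifts. We have to show that its class in $\Ext^1_R(M,M)$ is zero. It is
enough to do so after localizing at each associated prime of $\Ext^1_R(M,M)$.

Write $M=F/K$ with $F$ free of finite rank. There is an exact sequence
$$0\to\End(M)\to\Hom(F,M)\to\Hom(K,M)\to\Ext^1(M,M)\to0.$$
At a prime of height at least $3$ the first three terms have depth at least $3,2,1$,
respectively. So the last term has positive depth there. At a regular prime of height at most
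$2$ the module $M$ is free. Hence every associated prime $\mathfrak q$ is a singular prime of
height $2$.

The completed strict henselization $R'$ of $R_{\mathfrak q}$ is a rational double point
$k[[x,y]]^\Gamma$, where $k$ is algebraically closed and $\Gamma\subset\operatorname{SL}_2(k)$ is
finite. The derivation $\delta$ extends to $R'$. By faithful flatness it suffices to lift it to
$M'=M\otimes_RR'$. Since $k[[x,y]]$ is normal and \'etale over $R'$ in codimension $1$, the
derivation extends further to $k[[x,y]]$. The reflexive hull of $M'\otimes_{R'}k[[x,y]]$ is
free over $k[[x,y]]$, so $\delta$ lifts to it. The module $M'$ is its direct summand of
$\Gamma$-invariants. Composing with the projection onto $M'$ gives the required lift.
\end{proof}

\begin{Cor}\label{Cor:prod}
Every modifying module over $R_0[[t]]$ has the form $M_0[[t]]$ for a modifying $R_0$-module
$M_0$. The ring $R_0[[t]]$ has an NCCR if and only if $R_0$ has one.
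\end{Cor}
\begin{proof}
Let $\nabla$ be a lift of $\partial/\partial t$ to a modifying module $M$, and put
$M_0=\ker\nabla$. The operator $\sum_k(-t)^k\nabla^k/k!$ projects $M$ onto $M_0$ along $tM$. It
follows that $M=M_0[[t]]$ and $\End(M)=\Lambda_0[[t]]$, where $\Lambda_0=\End(M_0)$. So $M_0$
is modifying. Conversely, if $M_0$ is modifying, then so is $M_0[[t]]$. The global dimensions
of $\Lambda_0$ and $\Lambda_0[[t]]$ differ by $1$.
\end{proof}

In particular, modifying modules are locally free at smooth points. The proof of the next
corollary follows Keller, Murfet and Van den Bergh \cite{KMV}, who treat rigid modules.

\begin{Cor}\label{Cor:grad}
Let $X=\Spec S$ be a conical symplectic singularity. If $(X,0)$ has an NCCR, then $S$ has an NCCR
$\End_S(M)$ with $M$ graded.
\end{Cor}
\begin{proof}
Suppose that $\widehat M$ gives an NCCR of $\widehat S$. Let $\nabla$ be a lift of the Euler
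derivation to $\widehat M$, and let $\m$ be the maximal ideal. Each eigenvalue of $\nabla$ on
$\m^k\widehat M/\m^{k+1}\widehat M$ is an eigenvalue on $\widehat M/\m\widehat M$ plus an
integer not less than $k$. So $\widehat M$ is the product of finite dimensional generalized
eigenspaces $M_c$, $c\in\C$, and $M_cS_i\subset M_{c+i}$. Thus $M=\bigoplus_cM_c$ is a finitely
generated $S$-module with completion $\widehat M$. Shifting the degrees in each coset of $\Z$
makes it $\Z$-graded.

Completion is exact and faithful on finitely generated graded modules. Hence $M$ is modifying
and $\End_S(M)$ has finite graded global dimension. Now apply Lemma \ref{Lem:filt} to the
filtration defined by the grading.
\end{proof}

\subsection{Graded deformations}\label{SS_def}
Let $X=\Spec S$ be a conical symplectic singularity and $\pi:Y\to X$ a $\mathbb Q$-factorial
terminalization. The $\C^\times$-action lifts to $Y$. Let $X^\circ$ be the union of the leaves
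of codimension at most $2$, and set $Y^\circ=\pi^{-1}(X^\circ)$. The complement of $X^\circ$ has
codimension at least $4$. The formal neighborhood of a singular point of $X^\circ$ is the
product of a Kleinian singularity and a formal polydisc, and over it $\pi$ is pulled back from
the minimal resolution. See \cite{Kaledin1,Namikawa} for these facts.

Fix a graded modifying $S$-module $M$ and put $\Lambda=\End_S(M)$. Let $\E$ be the quotient of
$\pi^*M|_{Y^\circ}$ by its torsion subsheaf.

\begin{Lem}\label{Lem:bundle}
The sheaf $\E$ is a $\C^\times$-equivariant vector bundle with the following properties.
\begin{enumerate}
\item $H^0(Y^\circ,\sEnd\,\E)=\Lambda$, and $H^i(Y^\circ,\sEnd\,\E)=0$ for $i=1,2$.
\item $H^0(Y^\circ,\E)=M$, and $H^1(Y^\circ,\E)$ is a finitely generated $S$-module supported
on $X\setminus X^\circ$.
\end{enumerate}
\end{Lem}
\begin{proof}
By Corollary \ref{Cor:prod}, the completion of $M$ at a point of $X^\circ$ is free or is pulled
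back from a reflexive module on a Kleinian singularity. On the minimal resolution such a module
gives a direct sum of tautological bundles. This sum and its endomorphism bundle have no higher
cohomology, and their sections are the module and its endomorphism algebra \cite{AV,KV}.
Therefore $\E$ is locally free, $M|_{X^\circ}$ is Cohen--Macaulay, and
$$R\pi_*\E=M|_{X^\circ},\qquad R\pi_*\sEnd\,\E=\Lambda|_{X^\circ}.$$
Now (1) holds because $\Lambda$ has depth at least $4$ along $X\setminus X^\circ$. Part (2)
follows from the reflexivity of $M$ and Grothendieck's finiteness theorem
\cite[VIII.2.3]{SGA2}.
\end{proof}

We give $Y^\circ$ the topology of $\C^\times$-stable open subsets, so that its structure sheaf
is a sheaf of graded algebras.

\begin{defi}\label{defi:def}
A {\it graded deformation} of $(X,Y^\circ)$ consists of the following data.
\begin{itemize}
\item A nonnegatively graded flat $\C[\hbar]$-algebra $A_\hbar$, not necessarily commutative,
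with $A_\hbar/\hbar A_\hbar=S$.
\item Sheaves $\A_k$, $k\geqslant1$, of graded flat $\C[\hbar]/(\hbar^k)$-algebras on $Y^\circ$
with $\A_1=\Str_{Y^\circ}$ and $\A_{k+1}/\hbar^k\A_{k+1}=\A_k$.
\item Compatible homomorphisms of graded $\C[\hbar]$-algebras $A_\hbar\to H^0(Y^\circ,\A_k)$
that reduce to $\pi^*$ for $k=1$.
\end{itemize}
\end{defi}

Deforming a vector bundle by means of the vanishing in Lemma \ref{Lem:bundle}(1) is a familiar
technique, see \cite{Kaledin2,Ces}. Some care is needed here, since $H^1(Y^\circ,\E)$ may be
nonzero.

\begin{Prop}\label{Prop:def}
For every graded deformation there is a finitely generated graded right $A_\hbar$-module $N$
without $\hbar$-torsion that has the following properties.
\begin{enumerate}
\item $N/\hbar N$ is a submodule of $M$ that coincides with $M$ over $X^\circ$.
\item $\End_{A_\hbar}(N)/\hbar\End_{A_\hbar}(N)=\Lambda$.
\item Any compatible system of $\C[\hbar]$-linear derivations of degree $0$ of $A_\hbar$ and
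the $\A_k$ lifts to an operator of degree $0$ on $N$.
\end{enumerate}
\end{Prop}
\begin{proof}
Cover $Y^\circ$ by finitely many stable affine open subsets on which $\E$ has a homogeneous
basis. We construct graded locally free right $\A_k$-modules $\E_k$ with $\E_1=\E$ and
$\E_{k+1}/\hbar^k\E_{k+1}=\E_k$. Given $\E_k$, lift its transition matrices to homogeneous
matrices over $\A_{k+1}$. The failure of the cocycle condition is a homogeneous \v{C}ech
$2$-cocycle with values in $\sEnd\,\E$. It is a coboundary by Lemma \ref{Lem:bundle}, so the
matrices can be corrected to define $\E_{k+1}$. Set
$$N=\bigoplus_{i\in\Z}\varprojlim_kH^0(Y^\circ,\E_k)_i.$$
This module has no $\hbar$-torsion, its degrees are bounded below, and $N/\hbar N$ embeds into
$M$. So $N$ is finitely generated.

Let $\partial_k:H^0(\E_k)\to H^1(\E)$ be the connecting map of the sequence
$$0\to\E\xrightarrow{\hbar^k}\E_{k+1}\to\E_k\to0.$$
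We have $\partial_{k+1}(\hbar\sigma)=\partial_k(\sigma)$ for $\sigma\in H^0(\E_k)$. So the
images of the $\partial_k$ form an ascending chain of $S$-submodules of $H^1(\E)$. It stabilizes
at some $k_0$. If $k>k_0$ and $\sigma\in H^0(\E_k)$ is homogeneous, then there is
$\sigma'\in H^0(\E_{k_0})$ such that $\sigma-\hbar^{k-k_0}\sigma'$ is homogeneous of the same degree
and lifts to $\E_{k+1}$. Repeating this, we see that $N$ and $H^0(\E_{k_0+1})$ have the same
image in $M$. The quotient of $M$ by this image has a finite filtration by subquotients of
$H^1(\E)$. This proves (1).

By (1), $M$ is the reflexive hull of $N/\hbar N$. Hence we have injections
$$\End(N)/\hbar\End(N)\hookrightarrow\End_S(N/\hbar N)\hookrightarrow\Lambda.$$
Since $H^1(\sEnd\,\E)=0$, every homogeneous endomorphism of $\E_k$ lifts to $\E_{k+1}$. So every
homogeneous element of $\Lambda$ comes from an endomorphism of $N$. This proves (2).

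A derivation of $\A_k$ lifts to $\E_k$ locally. The local lifts can be corrected to a global
lift of degree $0$, because $H^1(\sEnd\,\E_k)=0$. Two such lifts differ by an endomorphism of
$\E_k$, and this endomorphism lifts to $\E_{k+1}$. So the lifts can be chosen compatibly for all
$k$, which proves (3).
\end{proof}

\begin{Cor}\label{Cor:def}
Put $A=A_\hbar/(\hbar-1)A_\hbar$ and $P=N/(\hbar-1)N$. Then $P$ has a good filtration with
$\gr P=N/\hbar N$, and $B=\End_A(P)$ has a filtration with $\gr B=\Lambda$. If $\Lambda$ is an
NCCR, then $B$ has finite global dimension.
\end{Cor}
\begin{proof}
We have $N[\hbar^{-1}]=P[\hbar^{\pm1}]$. As $N$ is finitely presented, it follows that
$B=\End(N)/(\hbar-1)\End(N)$. So $N$ and $\End(N)$ are the Rees module and the Rees algebra of
filtrations on $P$ and $B$. It remains to use Proposition \ref{Prop:def}(2) and Lemma
\ref{Lem:filt}.
\end{proof}

\section{Application to symplectic singularities}\label{S_app}
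\subsection{Bimodules over the Joseph quotient}\label{SS_HC}
In this subsection and the next one, $\g$ has type $D_n$ ($n\geqslant4$) or $E_n$, and $G$ is the
corresponding simply connected group. Let $W$ be the Weyl group, $h$ the Coxeter number, and $b$
the trivalent vertex of the Dynkin diagram. We write $i\sim j$ for adjacent vertices. Note that
\begin{equation}\label{eq:h}
\dim\Orb=2h-2,\qquad h-1>n,
\end{equation}
since $h-1$ equals $2n-3$, $11$, $17$ or $29$.

We label integral central characters of $U(\g)$ by dominant integral weights, in such a way that
the trivial module has central character $\rho$. Let $J\subset U(\g)$ be the Joseph ideal and
put $A=U(\g)/J$. The ideal $J$ is maximal and has central character $\rho-\omega_b$, and
$\gr A=\C[\overline\Orb]$ for the PBW filtration \cite{Joseph,GS}.

Let $\HC$ be the category of finitely generated right $A$-modules with a compatible rational
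$G$-action. The modules $V\otimes A$, where $V$ is a finite dimensional $G$-module, are
projective and generate $\HC$. Therefore
\begin{equation}\label{eq:ext}
\Ext^i_{\HC}(P,P')=\Ext^i_A(P,P')^G.
\end{equation}
Equivalently, $\HC$ is the category of Harish-Chandra $U(\g)$-bimodules annihilated by $J$ on
the right. Its objects have finite length. We have $\HC=\bigoplus_\mu\HC_\mu$, where $\mu$ is the
left generalized central character, a dominant integral weight. Left translation functors act
on $\HC$, and translations in opposite directions are biadjoint.

We need the classification of simple Harish-Chandra bimodules and the Kazhdan--Lusztig
description of wall-crossing, see \cite{BG}, \cite[Kapitel 5--7, 16]{Jantzen} and \cite{KL}. The simple
bimodules with central character $\rho$ on both sides can be labeled $\mathsf L_w$, $w\in W$, so
that the following statements hold.
\begin{itemize}
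\item[(H1)] The translate of $\mathsf L_w$ to the central characters $(\mu,\nu)$ is simple if $sw<w$
for all simple reflections $s$ fixing $\mu$ and $ws<w$ for all those fixing $\nu$. Otherwise it
is zero. Every simple bimodule with central characters $(\mu,\nu)$ is obtained from exactly one
$w$. The quotient of $U(\g)$ by the maximal ideal with central character $\nu$ is obtained from
the longest element of the stabilizer of $\nu$.
\item[(H2)] Nonzero translates of $\mathsf L_x$ and $\mathsf L_y$ with the same right central
character have the same right annihilator if and only if $x,y$ lie in the same left cell.
\item[(H3)] If $sw<w$, then the left wall-crossing functor of $s$ takes the class $[\mathsf L_w]$ to
$2[\mathsf L_w]+\sum_{sy>y}\widetilde\mu(y,w)[\mathsf L_y]$. Here $\widetilde\mu$ is the symmetrized
Kazhdan--Lusztig $\mu$-function.
\end{itemize}

The next proposition says that the regular blocks of $\HC$ have the shape of zigzag algebras.
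These algebras are known to govern the action of Soergel bimodules on the subregular cell
\cite{KMMZ}. We include a proof in the form we need.

\begin{Prop}\label{Prop:zigzag}
If $\mu$ is singular, then $\HC_\mu$ is semisimple. If $\mu$ is regular, then $\HC_\mu$ has $n$ simple
objects $L_1,\dots,L_n$. The projective cover $Q_i$ of $L_i$ is also injective, and
$$\soc Q_i\cong L_i,\qquad\rad Q_i/\soc Q_i\cong\bigoplus_{j\sim i}L_j.$$
\end{Prop}
\begin{proof}
By (H1), the simple bimodule $A$ is a translate of $\mathsf L_{s_b}$. The left cell of $s_b$
consists of the elements that have a unique reduced expression, this expression ending in $s_b$
\cite[Proposition 3.8]{Lusztig}. These are the products $w_i=s_i\cdots s_b$ along the path from a vertex
$i$ to $b$. Since $J$ is maximal, (H2) shows that the simple objects of $\HC$ are the nonzero
translates of the $\mathsf L_{w_i}$.

The only left descent of $w_i$ is $s_i$. So $\HC_\mu$ has $n$ simple objects if $\mu$ is
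regular, one if $\mu$ lies on exactly one wall, and none otherwise. Translation within a facet is
an equivalence. Hence it is enough to consider $\HC_\rho$, with simple objects $L_i$, and the
blocks $\HC_{\rho-\omega_i}$, with simple objects $K_i$. Let
$T_i:\HC_\rho\to\HC_{\rho-\omega_i}$ be the translation functor and $T^i$ its adjoint. Then
$T_iL_i=K_i$ and $T_iL_j=0$ for $j\neq i$.

Put $Q_i=T^iK_i$. By adjunction, its head and its socle are both $L_i$. If $w_j<w_i$, then
$s_i$ is a left descent of $w_i$ but not of $w_j$. So $\widetilde\mu(w_j,w_i)$ equals $1$ if
$w_i=s_iw_j$ and $0$ otherwise \cite[(2.3.e)]{KL}. Left and right translations commute, and all
composition factors of $Q_i$ lie in $\HC$. Thus (H3) gives
$$[Q_i]=2[L_i]+\sum_{j\sim i}[L_j].$$

Suppose that $K_i$ is projective. Then its block is semisimple, so $K_i$ is also injective.
Hence $Q_i$ is projective and injective, and so is $T_jQ_i=K_j$ for each $j\sim i$. Since $K_b=A$
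is projective and the diagram is connected, all $K_i$ and $Q_i$ are projective and injective.

Finally, two distinct neighbors $j,j'$ of $i$ are not adjacent. So $L_{j'}$ does not occur in
$Q_j$, and $\Ext^1_\HC(L_j,L_{j'})=0$. It follows that $\rad Q_i/\soc Q_i$ is semisimple.
\end{proof}

\begin{Cor}\label{Cor:inf}
Every object of $\HC$ embeds into a projective object. The algebra $A$ has infinite global
dimension.
\end{Cor}
\begin{proof}
Every simple object is the socle of an object that is projective and injective. This gives the first
claim. Since projectives are injective, the nonprojective object $L_i$ has infinite projective
dimension in $\HC$. Now use (\ref{eq:ext}).
\end{proof}

The following lemma is where the branching of the diagram is used. The recursion in its proof is
the usual one for self-injective algebras with radical cube zero, compare \cite{BBK}.

\begin{Lem}\label{Lem:selfext}
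If $P\in\HC$ is not projective, then $\Ext^k_\HC(P,P)\neq0$ for some $k$ with
$1\leqslant k\leqslant h-2$.
\end{Lem}
\begin{proof}
We may assume that $P$ is indecomposable and lies in a regular block. Let $P_k$ be its $k$th
syzygy, with $P_0=P$. The block is the module category of a self-injective algebra. So all
$P_k$ are indecomposable and nonprojective, and they have the same self-extensions in positive
degrees.

We have $\rad^2P_k=0$. Indeed, a map $Q_i\to P_k$ that is nonzero on $\rad^2Q_i=\soc Q_i$ would be
a split injection. Moreover, $\soc P_k=\rad P_k$ unless $P_k$ is simple. Let $t_k,r_k\in\Z^n$ be the
classes of the head and the radical of $P_k$, and let $\mathsf C$ be the adjacency matrix of the
Dynkin diagram. The projective cover of $P_k$ has layers $t_k,\mathsf Ct_k,t_k$. So
$\soc P_{k+1}$ has class $t_k$, and $P_{k+1}/\soc P_{k+1}$ has class $\mathsf Ct_k-r_k$. Thus
$P_{k+1}$ is simple if and only if $\mathsf Ct_k=r_k$, and otherwise
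\begin{equation}\label{eq:rec}
t_{k+1}=\mathsf Ct_k-r_k,\qquad r_{k+1}=t_k.
\end{equation}

Let $(\cdot,\cdot)$ be the standard scalar product. The matrix $\mathsf C$ has an eigenvector $u$ with
positive entries and eigenvalue $2\cos(\pi/h)$. Suppose that no $P_k$ with $k\geqslant1$ is
simple. Then the positive numbers $x_k=(t_k,u)$ satisfy
$x_{k+1}=2\cos(\pi/h)x_k-x_{k-1}$. This forces $x_h=-x_0$, which is absurd. So some $P_k$ with
$k\geqslant 1$ is simple, and we may assume that $P=L_i$.

Define polynomials $p_k$ by $p_{-1}=0$, $p_0=1$, $p_{k+1}(x)=xp_k(x)-p_{k-1}(x)$. Put
$\tau_k=p_k(\mathsf C)e_i$, where $e_i$ is the $i$th basis vector. Let $m\geqslant1$ be minimal
with $P_m$ simple. By (\ref{eq:rec}) we have $t_k=\tau_k$ for $k<m$, and $\tau_m=0$. On the other hand,
$$(\tau_k,u)=(e_i,u)\,\frac{\sin((k+1)\pi/h)}{\sin(\pi/h)}.$$
Hence $m=h-1$. In particular,
$$\dim\Ext^k_\HC(L_i,L_i)=(\tau_k,e_i)\quad\text{for }0\leqslant k\leqslant h-2.$$

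Suppose that these numbers vanish for $1\leqslant k\leqslant h-2$. From $\tau_{h-1}=0$ and the
recursion we get $\tau_{h-1+k}=-\tau_{h-1-k}$. So $(\tau_k,e_i)=0$ for
$1\leqslant k\leqslant2h-3$. For $a\geqslant c$ we have
$p_ap_c=p_{a-c}+p_{a-c+2}+\dots+p_{a+c}$. As $\mathsf C$ is symmetric, it follows that the
vectors $\tau_0,\dots,\tau_{h-2}$ are orthonormal. Thus $h-1\leqslant n$, which contradicts
(\ref{eq:h}).
\end{proof}

\subsection{Minimal orbits of types $D$ and $E$}\label{SS_DE}
Conditions (i) and (ii) of Theorem \ref{Thm:min} are equivalent by Corollary \ref{Cor:grad}.

\begin{proof}[Proof of (ii)$\Rightarrow$(iii) in Theorem \ref{Thm:min}]
Put $S=\C[\overline\Orb]$ and $d=\dim\Orb=2h-2$. Suppose that $(\overline\Orb,0)$ has an NCCR. By
Corollary \ref{Cor:grad}, there is a graded $S$-module $M$ such that $\Lambda=\End_S(M)$ is an
NCCR.

{\it Step 1. We quantize $M$ to an object of $\HC$.} Here $X^\circ=Y^\circ=\Orb$. Let $A_\hbar$
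be the Rees algebra of $A$. Let $\A_k$ be the microlocalization of $A_\hbar/\hbar^kA_\hbar$: its
sections over the principal open set of a homogeneous $f\in S$ form the Ore localization at a
homogeneous lift of $f$. This is a graded deformation in the sense of Definition
\ref{defi:def}, and $\g$ acts on it by derivations of degree $0$. Let $N$, $P$ and
$B=\End_A(P)$ be as in Proposition \ref{Prop:def} and Corollary \ref{Cor:def}.

Consider the group $\widetilde G$ of pairs $(g,\varphi)$, where $g\in G$ and $\varphi$ is a graded
linear automorphism of $N$ with $\varphi(xa)=\varphi(x)g(a)$ for $x\in N$, $a\in A_\hbar$. Since $N$ is
finitely presented, $\widetilde G$ is a linear algebraic group acting rationally on $N$. Its Lie
algebra consists of the pairs $(\xi,\nabla)$, where $\nabla$ is a lift of degree $0$ of the derivation
$\xi\in\g$. By Proposition \ref{Prop:def}(3), this Lie algebra surjects onto $\g$. The surjection
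splits by Levi's theorem, and the splitting integrates to $G$. Thus $N$ is $G$-equivariant, and
$P\in\HC$.

{\it Step 2. The module $P$ is a generator over $A$ and is projective over $B$.} By Corollary
\ref{Cor:inf}, the nonzero module $P$ embeds into a free $A$-module. So its trace ideal is
nonzero, and hence equals the simple algebra $A$. Therefore $A$ is a direct summand of $P^{\oplus r}$
for some $r$. It follows that $P=\Hom_A(A,P)$ is a direct summand of the left $B$-module
$B^{\oplus r}$.

{\it Step 3. We have $\Ext^k_A(P,P)=0$ for $1\leqslant k\leqslant d-2$.} This is a version of the
Peskine--Szpiro acyclicity lemma. The module $\gr P$ is locally free on $\Orb$. So, by Lemma
\ref{Lem:filt}, $\Ext^k_A(P,P)$ is finite dimensional for $k>0$. If $V$ is a finite dimensional
left $B$-module, then $\gr V$ is annihilated by a homogeneous system of parameters of $S$. This is a
central regular sequence of length $d$ in $\Lambda$. Using Lemma \ref{Lem:filt} again, we get
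\begin{equation}\label{eq:grade}
\Ext^j_B(V,B)=0\quad\text{for }j<d.
\end{equation}

Let $F_\bullet\to P$ be a resolution by free $A$-modules of finite rank. Suppose that
$1\leqslant k\leqslant d-2$ and that the claim holds in all smaller positive degrees. Then there is an
exact sequence of left $B$-modules
$$0\to B\to\Hom_A(F_0,P)\to\dots\to\Hom_A(F_k,P)\to C\to0,$$
where $C$ is defined as the cokernel. By Step 2, this is a projective resolution of $C$ of length
$k+1<d$. So (\ref{eq:grade}) implies that $\Hom_B(V,C)=0$ for every finite dimensional $V$. But
$\Ext^k_A(P,P)$ is a finite dimensional submodule of $C$. Hence it is zero.

{\it Step 4.} Since $h-2\leqslant d-2$, Step 3, (\ref{eq:ext}) and Lemma \ref{Lem:selfext} show that
$P$ is projective in $\HC$. So it is a projective $A$-module. By Step 2 it is a progenerator,
and $B$ is Morita equivalent to $A$. But $B$ has finite global dimension by Corollary
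\ref{Cor:def}, while $A$ has infinite global dimension by Corollary \ref{Cor:inf}. This is a
contradiction.
\end{proof}

\begin{Rem}
In types $D$ and $E$, the algebra $S$ has no twisted NCCR in the sense of \cite{SVdB} either.
Indeed, $\Orb$ is a $\C^\times$-bundle over $Z=\Orb/\C^\times$ whose Chern class generates
$H^2(Z,\Z)$. The Gysin sequence gives $H^2(\Orb,\Z/m)=0$ for all $m$. So $\Orb$ has trivial
Brauer group, and a twisted NCCR would be an NCCR.
\end{Rem}

\subsection{Minimal orbits of the remaining types}\label{SS_BFG}
In type $A$ the variety $\overline\Orb$ has a symplectic resolution, and in type $C$ it is a
quotient singularity. So it remains to treat $B_n$ ($n\geqslant3$), $G_2$ and $F_4$.

Let $Z=\Orb/\C^\times\subset\mathbb P(\g)$. Then $S=\C[\overline\Orb]=\bigoplus_jH^0(Z,\Str(j))$,
and the canonical bundle of $Z$ is $\Str(-a)$, where $a=2n-2,\,3,\,8$, respectively. A sequence of
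vector bundles $E_1,\dots,E_r$ is a {\it rectangular block} if
$$E_1,\dots,E_r,\ E_1(1),\dots,E_r(1),\ \dots,\ E_1(a-1),\dots,E_r(a-1)$$
is a full exceptional collection in $D^b(Z)$. The next lemma is a form of the construction of
\cite{Kuz_Lef}.

\begin{Lem}\label{Lem:block}
Let $\mathcal F$ be the direct sum of the bundles in a rectangular block. Suppose that
\begin{equation}\label{eq:acm}
H^i(Z,\sEnd(\mathcal F)(j))=0\quad\text{for }0<i<\dim Z\text{ and all }j\in\Z.
\end{equation}
Then $\Lambda=\bigoplus_j\Hom(\mathcal F,\mathcal F(j))$ is an NCCR of $S$.
\end{Lem}
\begin{proof}
The algebra $\Lambda$ is the endomorphism algebra of the reflexive module
$\bigoplus_jH^0(\mathcal F(j))$. It is Cohen--Macaulay by (\ref{eq:acm}). Semiorthogonality gives
$\Lambda_{-1}=0$, and hence $\Lambda_j=0$ for all $j<0$. By Serre duality and (\ref{eq:acm}), the
bundle $\sEnd(\mathcal F)(j)$ has no higher cohomology for $j>-a$.

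So $\mathcal G=\mathcal F(-1)\oplus\dots\oplus\mathcal F(-a)$ is a tilting bundle, and
$\Ext^{>0}(\mathcal G,\mathcal F)=0$. Hence there is a bounded complex of finite sums of summands of
$\mathcal G$ with a quasi-isomorphism to $\mathcal F$. Let $\mathcal C$ be the cone of this map. Then
$\bigoplus_j\Hom(\mathcal F,\mathcal C(j))$ is a bounded complex of graded projective
$\Lambda$-modules. Its component of degree $j$ is exact for $j>0$, zero for $j<0$, and equal to
$\Lambda_0$ for $j=0$. Thus $\Lambda_0$ has finite projective dimension over $\Lambda$. The algebra
$\Lambda_0$ is triangular and so has finite global dimension. Therefore all simple graded
$\Lambda$-modules have finite projective dimension, and $\Lambda$ has finite global dimension.
\end{proof}

\begin{proof}[Proof of (iii)$\Rightarrow$(i) in Theorem \ref{Thm:min}]
We check (\ref{eq:acm}) for known rectangular blocks, using the Borel--Weil--Bott theorem.

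{\it Type $B_n$.} Here $Z$ is the Grassmannian of isotropic planes in $\C^{2n+1}$. Let $\mathcal R$ be
the dual of the tautological bundle. By \cite{Kuz_iso}, the bundles
$\Str,\mathcal R,\dots,S^{n-2}\mathcal R$ together with the spinor bundle $\mathcal S$ form a
rectangular block. For an irreducible summand of $\sEnd(\mathcal F)(j)$, write the sum of its highest
weight and $\rho$ as $(p,q,c_1,\dots,c_{n-2})$, where $p>q$ and $c_1>\dots>c_{n-2}>0$. There is no
cohomology unless $|p|,|q|,c_1,\dots,c_{n-2}$ are distinct and nonzero, so assume that they are.
The cohomology lies in degree $0$ if $q>c_1$ and in the top degree if $p<-c_1$. We claim that one
of these inequalities holds.
\begin{itemize}
\item For a summand coming from two symmetric powers, $p,q\in\frac12+\Z$, $p-q\leqslant2n-3$ and
$c=(n-\frac52,\dots,\frac12)$. So $|p|,|q|\geqslant n-\frac32$. Opposite signs would force $p=-q$,
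which is excluded.
\item For a symmetric power and $\mathcal S$, we have $p,q\in\Z$, $p-q\leqslant n-1$ and
$c=(n-2,\dots,1)$. So $|p|,|q|\geqslant n-1$, and the signs agree.
\item For two copies of $\mathcal S$, we have $p=q+1\in\frac12+\Z$, and $c$ is obtained from
$(n-\frac32,\dots,\frac12)$ by deleting one entry. As $p\neq-q$, the signs agree. Two consecutive
positive half-integers missing from $c$ must both exceed $c_1$.
\end{itemize}

{\it Type $G_2$.} Here $Z$ lies in the Grassmannian of planes in $\C^7$, and $\Str,\mathcal R$ is a
rectangular block \cite{Kuz_hyp}. For an irreducible summand of $\sEnd(\mathcal F)(j)$, the sum of the
highest weight and $\rho$ is $u\omega_1+v\omega_2$ with $u\in\{1,2,3\}$. Its values on the positive
coroots outside the Levi subalgebra are $v$, $u+3v$, $u+2v$, $2u+3v$, $u+v$. They all have the same
sign unless $-u\leqslant v\leqslant0$. In the latter case one of them is zero.

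{\it Type $F_4$.} Write $\mathcal V_\nu$ for the irreducible homogeneous bundle with highest
weight $\nu$, so that $\Str(1)=\mathcal V_{\omega_1}$. Put $\mathcal V=\mathcal V_{\omega_4}$, and let $\T$ be
the nonsplit extension of the tangent bundle by $\Str$. By \cite{Smirnov}, the bundles
$\Str,\mathcal V,\T$ form a rectangular block. Condition (\ref{eq:acm}) holds for
$-7\leqslant j\leqslant-1$ by semiorthogonality. By Serre duality it remains to treat $j\geqslant0$.

The pullback of $\T$ to $\Orb$ is the tangent bundle of $\Orb$. The composition factors of $\T$ are
$\Str$, $\mathcal D=\mathcal V_{\omega_2-\omega_1}$ and $\Str(1)$. We have $\T^*=\T(-1)$ and
$\mathcal V^*=\mathcal V(-1)$. Decomposing tensor products for the Levi factor of type $C_3$, we get
\begin{align*}
\mathcal V\otimes\mathcal V&=\mathcal V_{2\omega_4}\oplus\mathcal V_{\omega_3}\oplus\Str(1),\qquad
\mathcal V\otimes\mathcal D=\mathcal V_{\omega_2+\omega_4-\omega_1}\oplus\mathcal V_{\omega_3},\\
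\mathcal D\otimes\mathcal D&=\mathcal V_{2\omega_2-2\omega_1}\oplus\mathcal V_{2\omega_3-\omega_1}
\oplus\mathcal V_{2\omega_4}\oplus\Str(1).
\end{align*}
The bundle $\mathcal V_\nu$ has no higher cohomology if the coefficient of $\omega_1$ in $\nu$ is at
least $-1$. For $j=0$, the factors violating this condition occur only in summands isomorphic to
$\T^*$, $\T^*\otimes\mathcal V$ and $\T^*\otimes\T$. These have no higher cohomology, since the
collection is exceptional. For $j\geqslant1$ there is just one such factor, namely
$\mathcal V_{2\omega_2-2\omega_1}$ in $\T^*\otimes\T(1)=\T\otimes\T$. Its cohomology is
$V(\omega_2)$ in degree $1$.

The factor $\mathcal V_{\omega_2}=\mathcal D(1)$ occurs twice in $\T\otimes\T$. So $V(\omega_2)$ has
multiplicity $1$ in the Euler characteristic of $\T\otimes\T$, and it suffices to show that its
multiplicity in $H^0(\T\otimes\T)$ is at most $1$. The fiber of $\T$ at the lowest weight line
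is $F=\g/[\mathfrak p,\mathfrak p]$, where $\mathfrak p$ is the stabilizer of this line. The multiplicity
in question is $\dim\Hom_{\mathfrak p}(V(\omega_2),F\otimes F)$. Such a homomorphism is determined by
the image of the highest weight vector. This image has weight $\omega_2$ and is killed by the root
vector $f_1\in\g_{-\alpha_1}$. Let $v\in F$ be the highest root vector and $w=f_1v$. The
$\omega_2$-weight space of $F\otimes F$ is spanned by $v\otimes w$ and $w\otimes v$, and $f_1$
sends both to $w\otimes w\neq0$. So the multiplicity is at most $1$.
\end{proof}

\subsection{Terminalizations}\label{SS_term}
We use the following result of Namikawa \cite[Theorem 5.5]{Namikawa}. Let $X$ and $Y$ be as in
Theorem \ref{Thm:term}. There are flat $\C^\times$-equivariant Poisson deformations
$\mathcal X\to\mathbb A^m$ of $X$ and $\mathcal Y\to\mathbb A^m$ of $Y$, with $\mathcal X$ affine and
with contracting actions on $\mathcal X$ and on the bases. The morphism $\pi$ extends to an
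equivariant morphism $\mathcal Y\to\mathcal X$ over a finite map $\psi:\mathbb A^m\to\mathbb A^m$.
For general $t$, the induced map $\mathcal Y_t\to\mathcal X_{\psi(t)}$ is an isomorphism. Moreover,
$\mathcal Y$ is a locally trivial deformation of $Y$.

\begin{proof}[Proof of Theorem \ref{Thm:term}]
By Corollary \ref{Cor:grad}, the algebra $S=\C[X]$ has an NCCR $\Lambda=\End_S(M)$ with $M$
graded. Fix a general $t$. Pull back both families along the equivariant map
$\mathbb A^1\to\mathbb A^m$ sending $1$ to $t$ and along its composition with $\psi$. Let $A_\hbar$ be
the algebra of functions on the pullback of $\mathcal X$. Let $\A_k$ be the structure sheaves of
the infinitesimal neighborhoods of $Y^\circ$ in the pullback of $\mathcal Y$. This is a graded
deformation with $A=\C[\mathcal Y_t]$.

Let $P$ and $B=\End_A(P)$ be as in Corollary \ref{Cor:def}. The algebra $B$ has finite global
dimension. It is a maximal Cohen--Macaulay $A$-module, because $\gr B=\Lambda$ is one over $S$.
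The module $P$ is nonzero and torsion-free, because $\gr P$ is. The inclusion
$B\subset\End_A(P^{**})$ of reflexive modules is an equality in codimension $1$, and hence an
equality. So $\mathcal Y_t$ has an NCCR.

Let $y\in Y$. By local triviality, every fiber $\mathcal Y_{t'}$ with $t'$ close to $0$ contains a
point whose germ is isomorphic to $(Y,y)$. We may take $t'\in\C^\times t$. Then
$\mathcal Y_{t'}\cong\mathcal Y_t$, so $(Y,y)$ has an NCCR.
\end{proof}

Call two germs {\it stably isomorphic} if their completed local rings become isomorphic after
adjoining some formal variables to each. Theorems \ref{Thm:min} and \ref{Thm:term} and Corollary
\ref{Cor:prod} give the following criterion.

\begin{Cor}\label{Cor:crit}
Suppose that a $\mathbb Q$-factorial terminalization of a conical symplectic singularity $X$ has a
germ stably isomorphic to $(\overline\Orb,0)$, where $\Orb$ is the minimal orbit of type $D_n$
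$(n\geqslant4)$ or $E_n$. Then $(X,0)$ has no NCCR.
\end{Cor}

\subsection{Slices in the affine Grassmannian}\label{SS_slices}
Write $\lambda=\lambda_1+\dots+\lambda_r$, where the $\lambda_i$ are fundamental coweights. Let
$$\mathsf m:\mathcal Z=\overline{\Gr}{}^{\lambda_1}\widetilde\times\cdots\widetilde\times\,
\overline{\Gr}{}^{\lambda_r}\longrightarrow\overline{\Gr}{}^\lambda$$
be the convolution morphism. The variety $\mathcal Z$ is locally isomorphic to the product of the
$\overline{\Gr}{}^{\lambda_i}$. By \cite[Theorem 2.7]{KWWY}, the variety
$Y=\mathsf m^{-1}(\mathcal W^\lambda_\mu)$ is a $\mathbb Q$-factorial terminalization of
$\mathcal W^\lambda_\mu$.

We also need the results of Malkin, Ostrik and Vybornov \cite{MOV}. The smooth locus of
$\overline{\Gr}{}^{\lambda_i}$ is $\Gr^{\lambda_i}$. Let $\nu$ be maximal among the dominant
coweights less than $\lambda_i$. For simply laced $G$ there are two possibilities. Either
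$\lambda_i-\nu$ is a simple coroot, or it is the highest coroot of a connected subdiagram $I$ on whose
simple roots $\nu$ vanishes. In the second case $\mathcal W^{\lambda_i}_\nu$ is the closure of the
minimal orbit of type $I$.

\begin{proof}[Proof of Theorem \ref{Thm:slices}]
Suppose that $\mathcal W^\lambda_\mu$ has a projective symplectic resolution. Then the germ at its vertex has an
NCCR by \cite{Kaledin2}, and hence so does $\mathcal W^\lambda_\mu$, by Corollary \ref{Cor:grad}.

Now suppose that there is no such resolution, so that $Y$ is singular. The group $G[[z]]$ acts on
$\mathcal Z$ and on $\overline{\Gr}{}^\lambda$ through a finite dimensional quotient $H$. Since
$\mathcal W^\lambda_\mu$ is a transversal slice, the action map
$H\times\mathcal W^\lambda_\mu\to\overline{\Gr}{}^\lambda$ is smooth. By base change,
$H\times Y\to\mathcal Z$ is smooth. Its image $\mathcal Z'$ is open, and $\mathcal Z'$ and $Y$ have the
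same germs up to stable isomorphism. In particular, $\mathcal Z'$ is singular, so it contains a general
point of some component of the singular locus of $\mathcal Z$. The germ at such a point is stably
isomorphic to the germ of $\mathcal W^{\lambda_i}_\nu$ at its vertex, for some $i$ and some $\nu$ as above.

The coweight $\lambda_i$ is fundamental, so subtracting a simple coroot from it never gives a dominant
coweight. Hence we are in the second case, and the highest coroot of $I$ agrees with $\lambda_i$ on the
simple roots of $I$. So this highest coroot is a fundamental coweight for $I$. This excludes type
$A$. Thus $I$ has type $D_n$ ($n\geqslant4$) or $E_n$. By Corollary \ref{Cor:crit},
$\mathcal W^\lambda_\mu$ has no NCCR.

The last two paragraphs show that $\mathcal W^\lambda_\mu$ has no NCCR whenever $Y$ is singular. So it has an
NCCR if and only if $Y$ is smooth. If $\mu$ is zero or minuscule, then $\Gr^\mu$ is the unique closed
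orbit in $\overline{\Gr}{}^\lambda$, and therefore $\mathcal Z'=\mathcal Z$. In this case $Y$ is smooth if
and only if all $\overline{\Gr}{}^{\lambda_i}$ are smooth, that is, if and only if all $\lambda_i$ are
minuscule.
\end{proof}

\end{document}
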